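\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{On the Irreducibility Problem of\\ Brauer, Brauer and Hopf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $g\in\Z[x]$ be an irreducible polynomial of degree $d$ with $g(0)\neq 0$, and let $f(x)=(x-a_1)\cdots(x-a_m)$, where $a_1,\ldots,a_m$ are distinct integers. We prove that $g(f(x))$ is irreducible over $\Q$ whenever
$$
\max_{i,j}|a_i-a_j|\geq 4\cdot 15^dM(g),
$$
where $M(g)$ is the Mahler measure of $g$. The linear dependence on $M(g)$ is best possible. In particular, up to translation there are only finitely many $f$, of all degrees together, for which $g(f(x))$ is reducible. This settles a problem posed by A.~Brauer, R.~Brauer and H.~Hopf in 1926. We also solve the problem over an arbitrary number field. There the same finiteness statement holds when $g$ has no rational root, and when $g$ has a nonzero rational root all but finitely many exceptions belong to two explicit families.
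\end{abstract}

\section{Introduction}

A polynomial with integer coefficients that takes a small nonzero value at many integers tends to be irreducible. The first examples of this phenomenon are due to Schur \cite{schur}. Let us say that a polynomial $f$ is \emph{split} if
\begin{equation}\label{eq:f}
f(x)=(x-a_1)\cdots(x-a_m),
\end{equation}
where $m\geq2$ and $a_1,\ldots,a_m$ are distinct integers. In 1908 and 1909 Schur asked about the irreducibility of $f(x)\pm1$ and of $f(x)^{2^k}+1$.

The polynomial $f(x)-1$ can be treated in a few lines. Suppose that $f-1=PQ$ with nonconstant monic $P,Q\in\Z[x]$. Then $P(a_i)Q(a_i)=-1$, so that
$$
P(a_i)+Q(a_i)=0\qquad(i=1,\ldots,m).
$$
As the degree of $P+Q$ is less than $m$, we get $P=-Q$, which is impossible for monic polynomials.

In 1926 A.~Brauer, R.~Brauer and Hopf \cite{bbh} raised the question of the irreducibility of $g(f(x))$ for an arbitrary irreducible $g\in\Z[x]$ with $g(0)\neq0$. For $g$ of degree at most three, and for some special $g$ of higher degree, they showed that $g(f(x))$ is reducible for only finitely many split $f$, up to the translations $x\mapsto x+a$ with $a\in\Z$. Further special cases were treated by Wegner \cite{wegner} and by Dorwart and Ore \cite{dorwart-ore}. Seres \cite{seres} dealt with cyclotomic $g$, and thereby answered Schur's second question. Gy\H{o}ry \cite{gyory12,gyory34} solved the problem for all monic $g$ whose splitting field is a CM field, that is, a totally imaginary quadratic extension of a totally real field. For such $g$ his results even allow the roots of $f$ to lie in a totally real number field. More recently, Gy\H{o}ry, Hajdu and Tijdeman \cite{ght} obtained refined criteria for $g$ of degree at most three and for $g$ of CM type, and Bonciocat, Bugeaud, Cipu and Mignotte \cite{bbcm} gave criteria for quadratic $g$. We refer to \cite{ght} for a detailed history. As far as we know, the problem has remained open for a general $g$ of any degree $d\geq4$.

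Here we solve it for every $g$. For a split polynomial (\ref{eq:f}), put $\mu=\lceil m/2\rceil$ and
$$
\Delta(f)=\max_{i,j}|a_i-a_j|,\qquad V(f)=\max\left\{\frac{\Delta(f)}{4},\ \frac{\mu!}{2^{\mu}}\right\}.
$$
The second quantity in the maximum is the one that occurs in the irreducibility criterion of P\'olya \cite{polya}. Up to translation, only finitely many split polynomials have $\Delta(f)$ below a given bound. If $g(x)=g_d(x-\alpha_1)\cdots(x-\alpha_d)$, we write $M(g)=|g_d|\prod_{s}\max\{1,|\alpha_s|\}$ for the \emph{Mahler measure} of $g$.

\begin{thm}\label{thm:Q}
\emph{(Irreducibility over the rationals)} Let $g\in\Z[x]$ be a polynomial of degree $d\geq1$ that is irreducible over $\Q$ and satisfies $g(0)\neq0$. If $f$ is a split polynomial such that
\begin{equation}\label{eq:condition}
V(f)\geq15^dM(g),
\end{equation}
then $g(f(x))$ is irreducible over $\Q$.
\end{thm}

For fixed $d$, condition (\ref{eq:condition}) holds once $\Delta(f)$ exceeds a constant multiple of $M(g)$. As $M(g)\to\infty$, it also holds once $m$ exceeds $(2+o(1))\log M(g)/\log\log M(g)$. Neither order of magnitude can be lowered, for any $d\geq2$. For the first, take
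$$
f(x)=(x-1)\cdots(x-d+1)(x-b),\qquad g(x)=f(x)-x.
$$
By Hilbert's irreducibility theorem, $g$ is irreducible for infinitely many positive integers $b$. We have $M(g)\ll_d\Delta(f)$, and yet $g(x)$ divides $g(f(x))$. For the second, take $f(x)=(x-1)\cdots(x-m)$ and $\theta=2^{1/d}$. Since $|f(\theta')|>|f(\theta)|$ for every conjugate $\theta'\neq\theta$, the minimal polynomial $g$ of $f(\theta)$ has degree $d$. We have $M(g)\leq((m+2)!)^d$, and yet $x^d-2$ divides $g(f(x))$.

One may ask the same question over a number field $K$. Imaginary quadratic fields were considered in \cite{dorwart-ore,ght}. When $K$ has infinitely many units, a factor of $g(f(x))$ need not take bounded values at the points $a_i$, and infinite families of exceptions do appear. Our second result determines them. By Capelli's lemma it is enough to consider linear $g$.

\begin{thm}\label{thm:K}
\emph{(Irreducibility over a number field)} Let $K$ be a number field and let $\alpha\in K$ be nonzero. There is a number $C_1=C_1(K,\alpha)$ for which the following is true. If $f$ is split and $\Delta(f)\geq C_1$, then $f(x)-\alpha$ is reducible over $K$ if and only if $\alpha$ is rational and, for some monic $F\in\Z[x]$ and some integer $t$, one of the following conditions is satisfied:
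\begin{itemize}
\item $f=F(F+t)$, and $t^2+4\alpha$ is a square in $K$;
\item $\alpha=-s^4$ for an integer $s$, $f=F(F-s)(F+s)(F+t)$, and $t^2-4s^2$ is a square in $K$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:K}
Let $K$ be a number field, and let $g\in K[x]$ be irreducible over $K$ and have no rational root. Then, up to translation, there are only finitely many split polynomials $f$ such that $g(f(x))$ is reducible over $K$.
\end{cor}

Both alternatives in Theorem \ref{thm:K} occur infinitely often: take $\alpha=-1$, $K=\Q(\sqrt5)$, $F=x$, and let $t$ run through the solutions of $t^2-5y^2=4$. The number $C_1$ is independent of the degree of $f$. We cannot compute it, because the proof relies on a theorem of Corvaja and Zannier \cite{cz}, which comes from the Subspace Theorem.

One step in the proof of Theorem \ref{thm:K} is effective and uniform in the field. It describes all subfields of the fields defined by Schur's polynomials $f(x)\pm1$ of large degree. For a rational number $\alpha$, let $H(\alpha)$ be the larger of the absolute values of its numerator and denominator.

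\begin{thm}\label{thm:subfields}
\emph{(Subfields)} Let $\alpha$ be a nonzero rational number and let $f$ be a split polynomial whose degree $m$ satisfies
$$
2^{\sqrt m}>4H(\alpha)m^9.
$$
Then $f(x)-\alpha$ is irreducible over $\Q$. If $\theta$ is one of its roots, then every subfield of $\Q(\theta)$ has the form $\Q(F(\theta))$, where $f=h(F)$ with monic $h,F\in\Z[x]$. In particular, the Galois group of $f(x)-\alpha$ is primitive unless $f$ is a composition of two polynomials of degree at least two.
\end{thm}

If a split polynomial has the form $h(F)$, then the fibres of $F$ divide its roots into sets that have equal sums of $k$-th powers for all $k<\deg F$. Thus the exceptional polynomials in Theorems \ref{thm:K} and \ref{thm:subfields} come from ideal solutions of the Prouhet--Tarry--Escott problem.

The plan of the article is the following. Section \ref{sec:auxiliary} collects the auxiliary results. In Section \ref{sec:split} we locate the roots of $f(x)-y$ for small $y$. In Section \ref{sec:Q} we show that a factor of $g(f(x))$ in $\Z[x]$ is bounded on the whole lemniscate $|f(z)|\leq1$. This controls all digits of its expansion in base $f$, and Theorem \ref{thm:Q} follows. Theorem \ref{thm:subfields} is established in Section \ref{sec:subfields}, and Theorem \ref{thm:K} and its corollary in Section \ref{sec:K}.

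\section{Auxiliary Results}\label{sec:auxiliary}

Of the results in this section, only Lemma \ref{lem:polya} is needed for Theorem \ref{thm:Q}. The others may be consulted when they are called upon.

All algebraic numbers are regarded as complex numbers. We denote by $H(u)$ the absolute multiplicative Weil height of $u$, which agrees with the notation above when $u$ is rational. Conjugate numbers have the same height, and $H(u/v)\leq H(u)H(v)$. If $cu$ is an algebraic integer for a positive integer $c$, and all conjugates of $u$ have absolute value at most $X\geq1$, then $H(u)\leq cX$.

\begin{lem}\label{lem:polya}
\emph{(P\'olya \cite{polya})} Let $r\in\Z[x]$ have degree $e\geq 1$, and let $b_0<\cdots<b_e$ be integers. Then $\max_i|r(b_i)|\geq e!/2^e$.
\end{lem}

\begin{proof}
The leading coefficient of $r$ equals $\sum_i r(b_i)/\prod_{j\neq i}(b_i-b_j)$. It is a nonzero integer, and the $i$-th denominator is at least $i!(e-i)!$ in absolute value.
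\end{proof}

\begin{lem}\label{lem:capelli}
\emph{(Capelli)} Let $K$ be a number field, let $g\in K[x]$ be irreducible with a root $\alpha$, and let $f\in K[x]$ be nonconstant. Then $g(f(x))$ is irreducible over $K$ if and only if $f(x)-\alpha$ is irreducible over $K(\alpha)$.
\end{lem}

\begin{proof}
If $f(\theta)=\alpha$, then both statements say that $[K(\theta):K]=\deg f\cdot\deg g$.
\end{proof}

\begin{lem}\label{lem:gauss}
Let $f\in\Z[x]$ be monic and nonconstant, let $\alpha$ be algebraic, and let $c$ be a positive integer such that $c\alpha$ is an algebraic integer. Suppose that $f-\alpha=P_1\cdots P_D$ with monic polynomials $P_k$. Then for every $A\in\Z[x]$ and every $J\subseteq\{1,\ldots,D\}$ the coefficients of $c\prod_{k\in J}(P_k-A)$ are algebraic integers.
\end{lem}

\begin{proof}
Let $v$ be a finite place of a number field containing all the coefficients, and let $|P|_v$ be the largest $v$-adic absolute value of a coefficient of $P$. By Gauss's lemma, $|P|_v$ is multiplicative in $P$. As $P_k$ is monic, $|P_k|_v\geq1$, and hence $|P_k-A|_v\leq|P_k|_v$. Therefore
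$$
\Bigl|\prod_{k\in J}(P_k-A)\Bigr|_v\leq\prod_{k=1}^D|P_k|_v=|f-\alpha|_v\leq|c|_v^{-1}.
$$
\end{proof}

In the next three statements, $\Gamma$ is a finitely generated multiplicative group of algebraic numbers and $\varepsilon$ is a positive real number.

\begin{lem}\label{lem:gelfond}
\emph{(Gelfond)} Only finitely many $w\in\Gamma$ satisfy $0<|w-1|<H(w)^{-\varepsilon}$.
\end{lem}

\begin{proof}
See \cite[Section 5.4]{bg}.
\end{proof}

\begin{lem}\label{lem:cz}
\emph{(Corvaja and Zannier)} Consider the real $u\in\Gamma$ such that $|u|>1$ and the distance from $u$ to the nearest integer is positive and less than $H(u)^{-\varepsilon}$. For all but finitely many of them, every conjugate of $u$ other than $u$ has absolute value less than one.
\end{lem}

\begin{proof}
This is contained in the Main Theorem of \cite{cz}, with $\delta=q=1$.
\end{proof}

\begin{cor}\label{cor:cz}
There is a number $\delta=\delta(\Gamma,\varepsilon)>0$ for which the following is true. If $u\in\Gamma$ and $q\in\Z$ satisfy $|q|\geq2$ and $|u-q|<\delta H(u)^{-\varepsilon}$, then every conjugate of $u$ other than $u$ has absolute value less than one.
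\end{cor}

\begin{proof}
We may assume that $\Gamma$ is stable under complex conjugation. Take $\delta\leq1/2$, so that $|u|>1$. The number $w=\bar u/u\in\Gamma$ satisfies
$$
|w-1|\leq2|u-q|<2\delta H(w)^{-\varepsilon/2}.
$$
If $\delta$ is small enough, then $w=1$ by Lemma \ref{lem:gelfond}, so $u$ is real. If $u$ is a rational integer, there is nothing to prove. Otherwise Lemma \ref{lem:cz} applies, and its finitely many exceptions are excluded by decreasing $\delta$.
\end{proof}

The last lemma accounts for the second family in Theorem \ref{thm:K}. Its proof is the usual descent by passing to the other root of a quadratic equation.

\begin{lem}\label{lem:descent}
Let $A,B,F\in\Q[x]$ be monic and nonconstant, with $\deg A>\deg B$, and let $\nu\neq0$ and $\gamma$ be rational numbers such that
$$
A^2-FAB+\nu B^2=\gamma.
$$
If all roots of $A$ and $B$ are rational, then $B=F$, $A=F^2-\nu$, $\gamma=\nu^2$, and $\nu$ is the square of a rational number.
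\end{lem}

\begin{proof}
Define $U_j\in\Q[y]$ by $U_0=1$, $U_1=y$ and $U_{j+1}=yU_j-\nu U_{j-1}$. These are rescaled Chebyshev polynomials of the second kind, and the roots of $U_j$ are
$$
2\sqrt\nu\cos\frac{i\pi}{j+1}\qquad(i=1,\ldots,j).
$$
We claim that if $X,Y$ are monic, $\deg X>\deg Y\geq0$, and $X^2-FXY+\nu Y^2$ is a constant $\gamma'$, then $(X,Y)=(U_{j+1}(F),U_j(F))$ for some $j\geq0$. We argue by induction on $\deg Y$. Put $Z=FY-X$, so that $XZ=\nu Y^2-\gamma'$. If $Y=1$, then $XZ$ is constant, so $Z=0$ and $X=F$. If $\deg Y\geq1$, then $Z/\nu$ is monic of degree $2\deg Y-\deg X<\deg Y$, and
$$
Y^2-FY(Z/\nu)+\nu(Z/\nu)^2=\gamma'/\nu.
$$
By induction $(Y,Z/\nu)=(U_j(F),U_{j-1}(F))$ for some $j\geq1$, and so $X=FY-Z=U_{j+1}(F)$. This proves the claim.

Thus $A=U_{j+1}(F)$ and $B=U_j(F)$ with $j\geq1$. Each root of $U_jU_{j+1}$ is the value of $F$ at a root of $AB$, so it is rational. Suppose that $j\geq2$. Then $2\sqrt\nu\cos\frac{\pi}{j+1}$ and $2\sqrt\nu\cos\frac{\pi}{j+2}$ are nonzero rational numbers. On squaring, we find that $\cos\frac{2\pi}{j+1}$ and $\cos\frac{2\pi}{j+2}$ are rational. Hence $j+1$ and $j+2$ both lie in $\{3,4,6\}$, and $j=2$. But then the quotient of our two rational numbers is $\sqrt2$. So $j=1$, and the rationality of the roots of $U_2=y^2-\nu$ shows that $\nu$ is a square. Substituting $A=F^2-\nu$ and $B=F$ gives $\gamma=\nu^2$.
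\end{proof}

\section{Split Polynomials}\label{sec:split}

The derivative of a split polynomial is large at all of its roots. As a result, the roots hardly move when a constant is subtracted. This observation is classical; it underlies, for instance, the construction of Ankeny, Brauer and Chowla \cite{abc}. We need it in a form that is uniform in the degree.

\begin{defin}
For a split polynomial (\ref{eq:f}), put
$$
T=\min_i|f'(a_i)|\quad\text{and}\quad\Lambda=T/m.
$$
We call $f$ \emph{centered} if $f(0)=0$ and $|f'(0)|=T$. For $I\subseteq\{1,\ldots,m\}$, we write $f_I(x)=\prod_{j\in I}(x-a_j)$.
\end{defin}

Every split polynomial has a centered translate, and for a centered polynomial
\begin{equation}\label{eq:T}
T=\prod_{j=1}^m\max\{1,|a_j|\}.
\end{equation}

\begin{prop}\label{prop:split}
Let $f$ be a split polynomial.
\begin{enumerate}
\item We have $\Lambda\geq V(f)/2$.
\item If $y\in\CC$ and $|y|\leq\Lambda/4$, then the roots of $f(x)-y$ can be labelled $x_1(y),\ldots,x_m(y)$ in such a way that
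\begin{equation}\label{eq:roots}
\frac{|y|}{2|f'(a_i)|}\leq|x_i(y)-a_i|\leq\frac{2|y|}{|f'(a_i)|}\leq\frac1{2m}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
We take the two statements in turn.
\begin{enumerate}
\item A product of $k$ distinct nonzero integers has absolute value at least $w(k)=\lfloor k/2\rfloor!\,\lceil k/2\rceil!$. Every root of $f$ is at distance at least $\Delta(f)/2$ from the smallest root or from the largest one. Hence $T\geq w(m-2)\Delta(f)/2$. As $m\leq4w(m-2)$ for all $m\geq2$, we get $\Lambda\geq\Delta(f)/8$.

We also have $T\geq w(m-1)\geq((\mu-1)!)^2$. Since $m\leq2\mu$ and $2^\mu(\mu-1)!\geq\mu^2$, it follows that $\Lambda\geq\mu!/2^{\mu+1}$.

\item We may assume that $y\neq0$. For $0<|z-a_i|\leq1/(2m)$, the quotient
\begin{equation}\label{eq:quotient}
\frac{|f(z)|}{|f'(a_i)|\,|z-a_i|}=\prod_{j\neq i}\left|1+\frac{z-a_i}{a_i-a_j}\right|
\end{equation}
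lies strictly between $1/2$ and $2$. Hence $|f(z)|>|y|$ on the circle with center $a_i$ and radius $2|y|/|f'(a_i)|\leq1/(2m)$. By Rouch\'e's theorem, this circle encloses exactly one root $x_i(y)$ of $f(x)-y$. The $m$ discs are disjoint, so all roots are accounted for. The lower bound follows by putting $z=x_i(y)$ in (\ref{eq:quotient}).\qedhere
\end{enumerate}
\end{proof}

\section{Irreducibility over the Rationals}\label{sec:Q}

This section is devoted to Theorem \ref{thm:Q}. Fix a split polynomial $f$. For $A\in\CC[x]$, define
$$
\|A\|=\max_{|f(z)|\leq1}|A(z)|=\max_{|f(z)|=1}|A(z)|,
$$
where the second equality is the maximum principle. Suppose that $\Lambda\geq5$. By (\ref{eq:roots}), for every $z$ with $|f(z)|\leq1$ there is an index $i$ such that
\begin{equation}\label{eq:z}
|z-a_i|\leq\frac2{|f'(a_i)|}\leq\frac2T\leq\frac14.
\end{equation}
The theorem will be deduced from three lemmas.

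\begin{lem}\label{lem:factor}
Let $g\in\Z[x]$ have degree $d\geq1$ and satisfy $g(0)\neq0$, and suppose that $\Lambda\geq\max\{4M(g),5d\}$. If $R$ divides $g(f(x))$ in $\Z[x]$, then
$$
\|R\|\leq2\cdot5^dM(g).
$$
\end{lem}

\begin{proof}
Let $g_d$ be the leading coefficient of $g$ and let $\alpha_1,\ldots,\alpha_d$ be its roots. Since $|\alpha_s|\leq M(g)\leq\Lambda/4$, the roots of $g(f(x))$ are the $dm$ numbers $x_j(\alpha_s)$. Let $z$ and $i$ be as in (\ref{eq:z}). The integer $R(a_i)$ divides $g(0)$, so
$$
|R(z)|\leq|g(0)|\left|\frac{R(z)}{R(a_i)}\right|\leq|g(0)|\prod_{s=1}^d\prod_{j=1}^m\left(1+\frac{|z-a_i|}{|a_i-x_j(\alpha_s)|}\right).
$$
By (\ref{eq:roots}) and (\ref{eq:z}), the last fraction is at most $4/|\alpha_s|$ when $j=i$. When $j\neq i$, its denominator is at least $3/4$, so the fraction is at most $3/T$. Consequently,
$$
|R(z)|\leq e^{3d/\Lambda}|g(0)|\prod_{s=1}^d\left(1+\frac4{|\alpha_s|}\right)=e^{3d/\Lambda}|g_d|\prod_{s=1}^d(|\alpha_s|+4)\leq2\cdot5^dM(g).
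$$
\end{proof}

\begin{lem}\label{lem:division}
Suppose that $\Lambda\geq5$, and let $A=r+fB$, where $A,B,r\in\CC[x]$ and $\deg r<m$. Then $|r(a_j)|\leq\|A\|$ for all $j$, and $\|B\|\leq3\|A\|$.
\end{lem}

\begin{proof}
The first assertion holds because $r(a_j)=A(a_j)$. By Lagrange interpolation, $r=\sum_jA(a_j)\ell_j$, where
$$
\ell_j(x)=\frac{f(x)}{f'(a_j)(x-a_j)}.
$$
Let $|f(z)|\leq1$ and let $i$ be as in (\ref{eq:z}). Then $|\ell_i(z)|\leq(1+2/T)^{m-1}$ by (\ref{eq:quotient}), while $|\ell_j(z)|\leq2/T$ for $j\neq i$. Hence
$$
\|r\|\leq\left(e^{2/\Lambda}+2/\Lambda\right)\|A\|\leq2\|A\|.
$$
On the curve $|f(z)|=1$ we have $|B(z)|=|A(z)-r(z)|\leq3\|A\|$.
\end{proof}

\begin{lem}\label{lem:digit}
Let $r\in\Z[x]$ satisfy $\deg r<m$ and $|r(a_i)|<V(f)$ for all $i$. Then $\deg r\leq(m-1)/2$.
\end{lem}

\begin{proof}
Suppose first that $V(f)=\Delta(f)/4$. The integer $r(a_i)-r(a_j)$ is divisible by $a_i-a_j$ and has absolute value less than $\Delta(f)/2$. It therefore vanishes whenever $|a_i-a_j|\geq\Delta(f)/2$. So $r$ takes the same value at the smallest and the largest root of $f$, and then it takes this value at every root. Since $\deg r<m$, the polynomial $r$ is constant.

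Suppose next that $V(f)=\mu!/2^\mu$. The sequence $e!/2^e$ is nondecreasing for $e\geq1$, so Lemma \ref{lem:polya} gives $\deg r\leq\mu-1\leq(m-1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Q}]
By (\ref{eq:condition}) and Proposition \ref{prop:split},
$$
\Lambda\geq15^dM(g)/2\geq\max\{4M(g),5d\}.
$$
Suppose that $g(f(x))$ is reducible over $\Q$. By Gauss's lemma, $g(f(x))=R_1R_2$ with nonconstant $R_1,R_2\in\Z[x]$. Both factors have degree less than $dm$, so repeated division by $f$ gives
$$
R_j=\sum_{k=0}^{d-1}r_{j,k}f^k,\qquad r_{j,k}\in\Z[x],\quad\deg r_{j,k}<m.
$$
It follows from Lemmas \ref{lem:factor} and \ref{lem:division} that
$$
|r_{j,k}(a_i)|\leq3^k\|R_j\|\leq2\cdot3^{d-1}5^dM(g)<V(f)
$$
for all $i$, $j$ and $k$. By Lemma \ref{lem:digit}, each $r_{j,k}$ has degree at most $(m-1)/2$.

Put $\Phi_j(x,y)=\sum_kr_{j,k}(x)y^k$. The polynomial $\Phi_1(x,y)\Phi_2(x,y)-g(y)$ has degree less than $m$ in $x$, and it vanishes when $f(x)$ is substituted for $y$. By the uniqueness of the expansion in base $f$, it is the zero polynomial. Thus $\Phi_1\Phi_2=g(y)$, and so $\Phi_1$ and $\Phi_2$ do not involve $x$. They are nonconstant, because $R_1$ and $R_2$ are. This contradicts the irreducibility of $g$.
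\end{proof}

\section{Subfields of the Fields Defined by Schur's Polynomials}\label{sec:subfields}

Our goal here is Theorem \ref{thm:subfields}. Let $\alpha$ be a nonzero rational number with denominator $c$, and let $f$ be a centered split polynomial with $\Lambda\geq4|\alpha|$. Suppose that
$$
f-\alpha=P_1\cdots P_D,
$$
where $P_1,\ldots,P_D$ are the distinct conjugates over $\Q$ of a monic polynomial of degree $n=m/D$. By Proposition \ref{prop:split}, there is a partition $I_1,\ldots,I_D$ of $\{1,\ldots,m\}$ such that $P_k=\prod_{j\in I_k}(x-x_j(\alpha))$. So $P_k$ is close to the integer polynomial $f_{I_k}$. In the spirit of Runge's method, we estimate the norm of the difference.

\begin{prop}\label{prop:norm}
In this situation there is an index $l$ such that the polynomials
$$
A=f_{I_l}\quad\text{and}\quad W=\prod_{k=1}^D(P_k-A)
$$
have the following properties.
\begin{enumerate}
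\item $cW\in\Z[x]$, and $A$ divides $W+\alpha$.
\item $|W(z)|\leq2^{D+2}|\alpha|m^9$ whenever $|z|=4$.
\item If $W$ is not constant, then $2^{\sqrt m}\leq4H(\alpha)m^9$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $Y_k=\prod_{j\in I_k}(4+|a_j|)$, and choose $l$ so that $Y_l$ is minimal.
\begin{enumerate}
\item The coefficients of $W$ are rational, since the Galois group permutes its factors. Hence $cW\in\Z[x]$ by Lemma \ref{lem:gauss}. Modulo $A$ we have $W\equiv f-\alpha\equiv-\alpha$.

\item Put $\eta=2|\alpha|/T\leq1/(2m)$, so that $|x_j(\alpha)-a_j|\leq\eta$ for all $j$. Let $|z|=4$. Then $|f_{I_k}(z)|\leq Y_k$, and on expanding $P_k(z)$ in the differences $x_j(\alpha)-a_j$ we find that
$$
|P_k(z)-f_{I_k}(z)|\leq Y_k\left((1+\eta/4)^n-1\right).
$$
For $k=l$ this gives $|P_l(z)-A(z)|\leq Y_ln\eta/2$. For $k\neq l$ it gives, together with $Y_l\leq Y_k$, the bound $|P_k(z)-A(z)|\leq2Y_k(1+\eta/4)^n$. As $(1+\eta/4)^m<2$,
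$$
|W(z)|\leq2^Dn|\alpha|\,\frac{Y_1\cdots Y_D}{T}.
$$
Each positive integer occurs at most twice among the $|a_j|$. So by (\ref{eq:T}),
$$
\frac{Y_1\cdots Y_D}{T}=4\prod_{a_j\neq0}\left(1+\frac4{|a_j|}\right)\leq4\prod_{i=1}^{m-1}\left(1+\frac1i\right)^8=4m^8.
$$

\item The conjugate polynomials $P_k-A$ have a common degree $e$. Suppose that $e\geq1$. The leading coefficient of $W$ is at least $1/c$ in absolute value, so Cauchy's inequality and Part 2 give
$$
4^{eD}\leq2^{D+2}|c\alpha|m^9,\quad\text{and hence}\quad2^{eD}\leq4H(\alpha)m^9.
$$
On the other hand, $W+\alpha$ is a nonzero multiple of $A$, so $eD\geq n$. Thus $eD\geq\max\{n,D\}\geq\sqrt m$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subfields}]
We may assume that $f$ is centered. The hypothesis forces $m>81$, so
$$
V(f)\geq\frac{\mu!}{2^\mu}\geq2^\mu\geq2^{\sqrt m}>15H(\alpha).
$$
Theorem \ref{thm:Q}, applied to $g(x)=cx-c\alpha$, shows that $f-\alpha$ is irreducible. Also, $\Lambda\geq4|\alpha|$ by Proposition \ref{prop:split}.

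Let $E$ be a subfield of $\Q(\theta)$ of degree $D$, and let $P_1$ be the minimal polynomial of $\theta$ over $E$. The coefficients of $P_1$ generate $E$, so $P_1$ has exactly $D$ conjugates $P_1,\ldots,P_D$. Their product is a monic rational polynomial of degree $m$ vanishing at $\theta$, so it equals $f-\alpha$. Let $A$ and $W$ be as in Proposition \ref{prop:norm}. By Part 3, $W$ is constant, so $P_k=A-\xi_k$ with constants $\xi_k$. It follows that $E=\Q(\xi_1)=\Q(A(\theta))$ and that $f=h(A)$, where $h(y)=\alpha+\prod_k(y-\xi_k)$. The coefficients of $h$ are the digits of $f$ in base $A$, so they are integers. This proves the statement about subfields, with $F=A$. If the Galois group is imprimitive, then $E$ can be chosen with $1<D<m$, and both $h$ and $F$ have degree at least two.
\end{proof}

\section{Irreducibility over a Number Field}\label{sec:K}

It remains to establish Theorem \ref{thm:K}. Corollary \ref{cor:K} follows from it and from Lemma \ref{lem:capelli}, on applying the theorem to a root $\alpha$ of $g$ and the field $K(\alpha)$.

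Each of the two conditions in the theorem implies reducibility, because
\begin{gather*}
F(F+t)-\alpha=(F+t/2)^2-(t^2+4\alpha)/4,\\
F(F-s)(F+s)(F+t)+s^4=(F^2+\lambda F-s^2)(F^2+\lambda'F-s^2),
\end{gather*}
where $\lambda$ and $\lambda'$ are the roots of $y^2-ty+s^2$.

Suppose that the converse fails. Then there is a sequence of centered split polynomials $f$, with $\Delta(f)\to\infty$, such that $f-\alpha$ is reducible over $K$ but the conclusion of the theorem does not hold. We pass to subsequences without changing notation. All limits are taken along the sequence, and implied constants do not depend on the term of the sequence. The degree $m$ is allowed to vary. Part 1 of Proposition \ref{prop:split} shows that
\begin{equation}\label{eq:growth}
T\to\infty,\qquad m/T\to0,\qquad2^m=T^{o(1)}.
\end{equation}

Let $L$ be the Galois closure of $K$ over $\Q$, and put $G=\Gal(L/\Q)$ and $N=\#G$. Fix a positive integer $c$ such that $c\alpha$ is an algebraic integer. By Theorem \ref{thm:Q} and Lemma \ref{lem:capelli}, we may assume that $f-\alpha$ is irreducible over $\Q(\alpha)$. Its monic irreducible factors $P_1,\ldots,P_D$ over $L$ are then conjugate over $\Q(\alpha)$, and $2\leq D\leq N$. We may assume that $D$ is fixed. Put $n=m/D$.

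For each $\sigma\in G$ we have $f-\sigma\alpha=\prod_k\sigma P_k$. Hence there is a partition $I(\sigma,1),\ldots,I(\sigma,D)$ of $\{1,\ldots,m\}$ such that
$$
\sigma P_k=\prod_{j\in I(\sigma,k)}(x-x_j(\sigma\alpha)),\qquad x_j(\sigma\alpha)=a_j+O(1/T).
$$
In particular,
\begin{equation}\label{eq:values}
\sigma P_k(a_i)=f_{I(\sigma,k)}(a_i)\,\bigl(1+O(m/T)\bigr)\qquad\text{for }i\notin I(\sigma,k).
\end{equation}
We abbreviate $I_k=I(\mathrm{id},k)$ and $f_k=f_{I_k}$, and we number the factors so that $f_1(0)=0$.

\begin{lem}\label{lem:unit}
Fix $\varepsilon>0$. Suppose that for each $f$ in the sequence there are indices $k$ and $i\notin I_k$ such that
$$
|f'(a_i)|\leq T^4\quad\text{and}\quad|P_k(a_i)-f_k(a_i)|\leq T^{-\varepsilon}.
$$
Then $\alpha$ is rational. If $D\geq3$, then moreover $P_1(a_i)=\cdots=P_D(a_i)$ once $T$ is large.
\end{lem}

\begin{proof}
Put $u_l=P_l(a_i)$ and $u=u_k$. The numbers $u_l$ are conjugates of $u$, and $u_1\cdots u_D=-\alpha$. By Lemma \ref{lem:gauss} with $A=0$, the numbers $cu$ and $c\prod_{l\neq k}u_l$ are algebraic integers, and their product is $-c^2\alpha$. Thus $2u$ lies in the finitely generated group $\Gamma$ of elements of $L$ that are units at all finite places not dividing $2c^2\alpha$.

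Let $T$ be large. For $i\notin I(\sigma,l)$, the number $f_{I(\sigma,l)}(a_i)$ is a nonzero integer dividing $f'(a_i)$, so (\ref{eq:values}) gives
\begin{equation}\label{eq:large}
1/2<|\sigma u_l|\leq2T^4.
\end{equation}
For each $\sigma$ this covers $D-1$ values of $l$. For the remaining value, $|\sigma u_l|\leq2^D|\sigma\alpha|$. Hence $H(2u)\ll T^4$, and
$$
|2u-2f_k(a_i)|\,H(2u)^{\varepsilon/5}\ll T^{-\varepsilon/5}\to0.
$$
By Corollary \ref{cor:cz}, every conjugate of $u$ other than $u$ has absolute value less than $1/2$. In view of (\ref{eq:large}), this means that $\sigma u_l=u$ for each of the $N(D-1)$ pairs $(\sigma,l)$ with $i\notin I(\sigma,l)$.

The total number of pairs $(\sigma,l)$ with $\sigma u_l=u$ is $ND/[\Q(u):\Q]$. Therefore
$$
[\Q(u):\Q]\leq\frac D{D-1}.
$$
If $u$ is rational, as it must be when $D\geq3$, then all the $u_l$ are equal to $u$, and $\alpha=-u^D$. Otherwise $D=2$ and $u$ is quadratic. In that case the pairs found above are the only ones with $\sigma u_l=u$. So $u_1$ and $u_2$ are the two distinct conjugates of $u$, and $\alpha=-u_1u_2$ is again rational.
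\end{proof}

\begin{lem}\label{lem:two}
We have $D=2$.
\end{lem}

\begin{proof}
Suppose that $D\geq3$. By (\ref{eq:T}), $|f_2(0)f_3(0)|\leq T$, so we may assume that $|f_2(0)|\leq T^{1/2}$. By (\ref{eq:growth}) and (\ref{eq:values}), $|P_2(0)-f_2(0)|\leq T^{-1/3}$ for large $T$. Lemma \ref{lem:unit} shows that the numbers $P_l(0)$ are all equal. As their product is $-\alpha$, they are bounded. By (\ref{eq:values}), the nonzero integers $f_2(0),\ldots,f_D(0)$ are bounded too. It follows that the roots of $f_2,\ldots,f_D$ are bounded, and hence so are $n$ and $m$. Since $\Delta(f)\to\infty$, some root of $f_1$ tends to infinity in absolute value.

Let $b$ be a root of $f_3$. As $b$ and $m$ are bounded, we have $|f'(b)|\ll T$ by (\ref{eq:T}), and $|P_2(b)-f_2(b)|\ll1/T$ by (\ref{eq:values}). A second application of Lemma \ref{lem:unit} gives $P_1(b)=P_2(b)$. But (\ref{eq:values}) shows that $P_2(b)$ is bounded, whereas $|P_1(b)|\sim|f_1(b)|\to\infty$.
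\end{proof}

\begin{lem}\label{lem:rational}
The number $\alpha$ is rational.
\end{lem}

\begin{proof}
Put $T_1=\prod_{j\in I_1}\max\{1,|a_j|\}$, so that $|f_2(0)|=T/T_1$. Let $b$ be a root of $f_2$ of least absolute value, and put $\rho=|b|$. Then $\rho\geq1$ and $\rho^n\leq T/T_1$. We may assume that
$$
\frac{\log T_1}{\log T}\to\tau\quad\text{and}\quad\frac{(n-1)\log\rho}{\log T}\to\omega,\qquad\text{where }\tau,\omega\in[0,1].
$$
There are three cases.

\textbf{Case 1.} Suppose that $\tau>0$. By (\ref{eq:values}),
$$
|P_2(0)-f_2(0)|\ll m/T_1=T^{-\tau+o(1)},
$$
so Lemma \ref{lem:unit} applies at the root $0$.

\textbf{Case 2.} Suppose that $\tau=0$ and $\omega<1$. For every $j$ we have $|b-a_j|+1\leq3\rho\max\{1,|a_j|\}$. Replacing the roots of $P_1$ by those of $f_1$ one at a time, we obtain
$$
|P_1(b)-f_1(b)|\ll n(3\rho)^{n-1}T_1/T=T^{\omega-1+o(1)}.
$$
Also, $|f'(b)|\leq(3\rho)^{2n}T\leq T^{3+o(1)}$. So Lemma \ref{lem:unit} applies at the root $b$.

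\textbf{Case 3.} Suppose that $\tau=0$ and $\omega=1$. We show that this cannot happen. From $\rho^{n-1}=T^{1+o(1)}$ and $\rho^n\leq T$ we get
$$
\rho=T^{o(1)},\qquad\rho^n=T^{1+o(1)},\qquad n\to\infty.
$$
Put $\kappa=\lfloor n/(4N)\rfloor$, so that $\rho^{2\kappa}=T^{1/(2N)+o(1)}$. For every set $J$ of $\kappa$ indices,
\begin{equation}\label{eq:J}
\prod_{j\in J}\max\{1,|a_j|\}\leq\rho^\kappa\prod_{j=1}^m\max\left\{1,\frac{|a_j|}\rho\right\}\leq\rho^\kappa\,\frac T{\rho^n}=\rho^\kappa T^{o(1)}.
\end{equation}

For a monic polynomial $P$ of degree $n$, let $S(P)$ be the $\kappa$-th elementary symmetric function of the squares of its roots. Up to sign, $S(P)$ is a coefficient of $P(x)P(-x)$. By Lemma \ref{lem:gauss},
$$
\beta=c^2\bigl(S(P_1)-S(f_1)\bigr)
$$
is an algebraic integer of $L$. The coefficients of $f_1$ are at most $2^nT_1=T^{o(1)}$ in absolute value, and those of $P_1-f_1$ are $O(n3^nT_1/T)$. Hence
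$$
|S(f_1)|\leq T^{o(1)}\quad\text{and}\quad|\beta|\leq T^{-1+o(1)}.
$$
For any $\sigma\in G$, the bound $|x_j(\sigma\alpha)|\leq2\max\{1,|a_j|\}$ and (\ref{eq:J}) give
$$
|S(\sigma P_1)|\leq2^n4^\kappa\rho^{2\kappa}T^{o(1)}=T^{1/(2N)+o(1)}.
$$
So the norm of $\beta$ from $L$ to $\Q$ is at most $T^{-1/2+o(1)}$ in absolute value, and $\beta=0$ for large $T$. Thus $S(P_1)=S(f_1)$ is rational. Since $P_2$ is conjugate to $P_1$, we conclude that $|S(P_2)|=|S(f_1)|\leq T^{o(1)}$.

On the other hand, $S(f_2)$ is a sum of positive terms, each of them at least $\rho^{2\kappa}$. The corresponding terms of $S(P_2)$ differ from these by factors $1+O(m/T)$. Hence $|S(P_2)|\geq\rho^{2\kappa}/2=T^{1/(2N)+o(1)}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
By Lemmas \ref{lem:two} and \ref{lem:rational}, $\alpha$ is rational and $f-\alpha=P_1P_2$, where $P_1$ and $P_2$ are conjugate over $\Q$. They are irreducible over $L$, while $f-\alpha$ is reducible over $K$, so $P_1,P_2\in K[x]$. Let $l$, $A$ and $W$ be as in Proposition \ref{prop:norm}. We no longer need the convention $f_1(0)=0$, and we renumber the factors so that $l=1$. Thus $A=f_1$. We may assume that one of the following two cases holds throughout the sequence.

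\textbf{Case 1.} Suppose that $W$ is constant. Then $W=-\alpha$, because $A$ divides $W+\alpha$. So $P_k=A+\lambda_k$, where $\lambda_1,\lambda_2\in K$ and $\lambda_1\lambda_2=-\alpha$. With $t=\lambda_1+\lambda_2$ we obtain
$$
f=A(A+t),\qquad t^2+4\alpha=(\lambda_1-\lambda_2)^2.
$$
Here $t=f_2-f_1$ is an integer. So the first condition of the theorem is satisfied, contrary to the choice of the sequence.

\textbf{Case 2.} Suppose that $W$ is not constant. By Proposition \ref{prop:norm}, $m$ is bounded, and $cW$ is an integer polynomial of bounded degree with bounded coefficients. We may therefore assume that $W$ is fixed. Let $\lambda_k\in K$ be the leading coefficient of $P_k-A$, and write
$$
P_2=A+\lambda_2B,
$$
where $B$ is monic and $1\leq\deg B<n$. As $A$ is a monic divisor of $W+\alpha$ and $B$ is a monic divisor of $W$, we may assume that $A$ and $B$ are fixed as well. The product $\nu=\lambda_1\lambda_2$ is the leading coefficient of $W$, so it is a fixed nonzero rational number.

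The roots of $P_1$ converge to those of $A$. Hence $\lambda_1\to0$, $|\lambda_2|\to\infty$, and $P_2/\lambda_2\to B$. By Hurwitz's theorem, a root of $B$ of multiplicity $j$ is the limit of $j$ roots of $P_2$. But the roots of $P_2$ lie within $O(1/T)$ of the roots of $f_2$, which are distinct integers. Consequently, the roots of $B$ are distinct integers, and $B$ divides $f_2$ once $T$ is large. In particular $B\in\Z[x]$, and by conjugation $P_1=A+\lambda_1B$.

Put $t=\lambda_1+\lambda_2\in\Q$, and define a monic nonconstant polynomial $F\in\Q[x]$ by $f_2=B(F+t)$. The identity $P_1P_2=f-\alpha$ reads
$$
A^2+tAB+\nu B^2=AB(F+t)-\alpha,\qquad\text{that is,}\qquad A^2-FAB+\nu B^2=-\alpha.
$$
By Lemma \ref{lem:descent}, there is a rational number $s$ such that
$$
\nu=s^2,\qquad B=F,\qquad A=F^2-s^2,\qquad\alpha=-s^4.
$$
Since $A$, $B$ and $f_2/B$ have integer coefficients, $F\in\Z[x]$ and $s,t\in\Z$. Finally,
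$$
f=F(F-s)(F+s)(F+t),\qquad t^2-4s^2=(\lambda_1-\lambda_2)^2.
$$
So the second condition of the theorem is satisfied. This again contradicts the choice of the sequence, and the proof is complete.
\end{proof}

\end{document}
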